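# Horizon-Free Learning Dynamics in Nonparametric Games

Claude

*Autonomous unpublished manuscript*

## Abstract

In a finite $n$-player game with $m$ actions per player, uncoupled learning dynamics can keep every player's regret at $O(\sqrt n\log m)$ forever. Much less is known when the action sets are infinite. Even for binary utilities of Littlestone dimension $d$, the best previous bound grows as $T^{1/4}$ with the horizon $T$. We consider general-sum games whose sequential fat-shattering dimension at scale $\alpha$ is at most $D\alpha^{-p}$, and show that **bounded regret can be guaranteed if and only if $p<1$**. For a fixed number of players, the optimal regret is $\Theta(D)$ when $p<1$, and it is $T^{1-1/p+o(1)}$ and unbounded when $p\ge1$. For $p<1/2$ our bound is $O(\sqrt nD)$. It gives regret $O(\sqrt n\,d)$ in games of Littlestone dimension $d$, and bounded regret in non-concave Lipschitz games. The dynamics tolerate an unknown amount of corruption in the players' strategies. The main technical contribution is a regret bound that also controls the learner's movement and needs no regularizer. We obtain it from the minimax theorem, so it is not accompanied by an efficient algorithm.

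## 1 Introduction

When every player of a repeated game has regret at most $R$ after $T$ rounds, the average joint play is an $(R/T)$-approximate coarse correlated equilibrium. Against an adversary, $R$ must grow as $\sqrt T$. Players who all follow a prescribed algorithm can do better, because they can make one another's feedback predictable. In finite general-sum games, the dependence on $T$ was reduced to $T^{1/4}$ (Syrgkanis et al., 2015), then to polylogarithmic (Daskalakis et al., 2021), and finally removed (Liu et al., 2026; Abbadi et al., 2026). The best current bound is $O(\sqrt n\log m)$ (Soleymani and Piliouras, 2026; Ha and Luo, 2026).

These bounds are vacuous when players choose from a continuum or from a function class. Adversarial online learning handles such classes by replacing $\log m$ with the Littlestone dimension or its real-valued version, the sequential fat-shattering dimension. Daskalakis and Golowich (2022) began the corresponding theory for games. They proved a bound of $\tilde O(\sqrt n\,d^{3/4}T^{1/4})$ for binary games of Littlestone dimension $d$. We know of no published improvement, and of no characterization of the games that admit bounded regret.

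**Our contributions.** We give such a characterization in terms of the growth of the dimension. Table 1 summarizes the results.

**Table 1.** Individual regret when all players follow the dynamics. Here $q=\lfloor 1/(2-2p)\rfloor+1$, and the lower bounds hold for two players and $T\ge D$ (or $T\ge d$).

| Games | Reference | Upper bound | Lower bound |
|---|---|---|---|
| $m$ actions | Soleymani and Piliouras (2026) | $\sqrt n\log m$ | |
| Littlestone dimension $d$ | Daskalakis and Golowich (2022) | $\tilde O(\sqrt n\,d^{3/4}T^{1/4})$ | |
| Littlestone dimension $d$ | **This work** | $\sqrt n\,d$ | $d$ |
| $0\le p<1/2$ | **This work** | $\sqrt n\,D$ | $D$ |
| $1/2\le p<1$ | **This work** | $n^qD$ | $D$ |
| $p=1$, fixed $n,D$ | **This work** | $T^{o(1)}$ | $\log T$ |
| $p>1$, fixed $n,D$ | **This work** | $T^{1-1/p+o(1)}$ | $T^{1-1/p}$ |

**Theorem 1** (Informal version of Theorem 7). *Suppose every player's dimension at scale $\alpha$ is at most $D\alpha^{-p}$. If $p<1$, there are deterministic uncoupled dynamics with regret $\mathrm{poly}(n)D$ at all times. If the players deviate by a total of $\hat S$, of which $\hat C_i$ is due to player $i$, her regret grows by $O(\sqrt{D\hat S}+\hat C_i)$. If $p\ge1$, regret $T^{1-1/p+o(1)}$ is achievable.*

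**Theorem 2** (Informal version of Theorem 12). *Even with two players and no deviations, all deterministic dynamics suffer regret $\Omega(D)$. They suffer $\Omega(\log T)$ if $p=1$, and $\Omega(T^{1-1/p})$ if $p>1$.*

**Techniques.** We start from the argument of Tsuchiya, Ito and Luo (2024) for corrupted finite games. A regret bound with a negative movement term, together with a lower bound on the regret, limits how much the players move. An adaptive learning rate then turns this into a bound on each player's regret that is robust to corruption.

Two obstacles arise in infinite games. First, no regularizer of bounded range is strongly convex in total variation on an infinite simplex. We therefore put the movement into the payoff of a minimax problem and solve the Bayesian dual. There, the learner is told facts about the comparator at a sequence of scales. The resulting jumps in its strategy act as corruption whose total is bounded by the dimension, and we smooth them out one scale at a time.

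Second, measuring movement by first differences makes each fact at scale $\alpha$ cost $\sqrt\alpha$ in this argument, which handles only $p<1/2$. Differences of order $q$ reduce the cost to about $\alpha^{1-1/(2q)}$ and reach the threshold $p=1$.

We do not determine the optimal dependence on $n$, or the $T^{o(1)}$ factor for $p\ge1$.

## 2 Preliminaries

**Notation and conventions.** Intervals of time consist of integers, and $\Delta g_t=g_t-g_{t-1}$. We write $X\lesssim Y$ if $X\le KY$ for a constant $K$ depending only on $p$. The Hellinger distance is $d_H(\mu,\nu)=\|\sqrt\mu-\sqrt\nu\|_2$. Its square is jointly convex, contracts under Markov kernels, and is subadditive over products. Moreover, $d_H^2\le\|\mu-\nu\|_1\le2d_H$ and $d_H^2\le\mathrm{KL}$.

### 2.1 Online learning and sequential dimension

A learner is given a set $A$ and a class $U\subseteq[0,1]^A$. In round $t$ it chooses a finitely supported distribution $x_t$ on $A$ and then observes $u_t\in\operatorname{conv}U$. Its regret is
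$$\mathrm{Reg}_T=\sup_{a\in A}\sum_{t=1}^T\langle\delta_a-x_t,u_t\rangle .$$

Consider a complete binary tree whose internal nodes carry pairs $(f,\rho)\in U\times\mathbb R$. A set $B\subseteq A$ *$\alpha$-shatters* the tree if, for every root-to-leaf path, some $a\in B$ has $f(a)\ge\rho+\alpha$ at each right turn and $f(a)\le\rho-\alpha$ at each left turn. The *sequential fat-shattering dimension* $\mathrm{sfat}_\alpha(B)$ is the largest depth of such a tree, with $\mathrm{sfat}_\alpha(\emptyset)=-1$. For binary $U$ and $\alpha\le1/2$, it is the Littlestone dimension. Adding the zero function to $U$ does not change it, so we assume $0\in U$.

For functions $v$ in the span of $U$ and signed measures $\nu$, define
$$\|v\|_U=\inf\Big\{\sum_l|\lambda_l|: v=\sum_l\lambda_lf_l,\ f_l\in U\Big\},\qquad \|\nu\|_*=\sup_{f\in U}|\langle\nu,f\rangle| .$$
Then $|\langle\nu,v\rangle|\le\|\nu\|_*\|v\|_U$, $\|\nu\|_*\le\|\nu\|_1$, and $\|u_t\|_U\le1$.

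### 2.2 Games in the honest and corrupted regimes

Player $i\in[n]$ has an arbitrary action set $A_i$ and a utility $u_i:\prod_jA_j\to[0,1]$. She knows $n$, the parameters $(p,D)$, and a class $U_i$ that contains $u_i(\cdot,a_{-i})$ for every $a_{-i}$. She need not know her utility function. The game has *complexity $(p,D)$*, where $D\ge1$, if each class satisfies $\mathrm{sfat}_\alpha(A_i)\le D\alpha^{-p}$ for all $\alpha\in(0,1]$.

In round $t$, her learner suggests $\hat x_{i,t}$, she plays a finitely supported $x_{i,t}$, and she observes $u_{i,t}=\mathbb E_{a_{-i}\sim x_{-i,t}}u_i(\cdot,a_{-i})$. Her regret $\mathrm{Reg}_{i,T}$ is that of the strategies she plays. Following Tsuchiya et al. (2024), put
$$\hat C_i=\sum_{t\le T}\|x_{i,t}-\hat x_{i,t}\|_1,\qquad\hat S=\sum_i\hat C_i .$$
The *honest regime* is $\hat S=0$.

### 2.3 Smooth sequences

Until Section 6 we take $p<1$, except in Theorem 7(ii). Set
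$$q=\lfloor1/(2-2p)\rfloor+1,\qquad\gamma=2q(1-p)-1>0 .$$
For a sequence $g$ in a normed space and an interval $I$, let
$$V_I(g)=\sum_{t:\,[t-q,t]\subseteq I}\|\Delta^qg_t\|^2 .$$
The *variation* is $P_T=V_{[1,T]}(u)$ in the norm $\|\cdot\|_U$. The *movement* is $M_T=V_{[1,T]}(x)$ in the norm $\|\cdot\|_1$. The next three lemmas are proved in Appendix B. Their constants depend only on $q$.

**Lemma 3** (Interpolation). *Let $|I|=N$, and let $t_1,\dots,t_q\in I$ have mutual distances at least $N/(4q)$. Let $\hat g_t=\sum_l\lambda_l(t)g_{t_l}$ be the Lagrange interpolant of $g$ at these nodes. Put $S=\sum_{[t-q,t]\subseteq I}\|\Delta^qg_t\|\le\sqrt{NV_I(g)}$. For $0\le i<q$ and $[t-i,t]\subseteq I$,*
$$|\Delta^i\lambda_l(t)|\lesssim N^{-i},\qquad\|\Delta^i(g-\hat g)_t\|\lesssim N^{q-i-1}S .$$

Fix a smooth $\varphi:\mathbb R\to[0,\pi/2]$ that equals $0$ on $(-\infty,1/3]$ and $\pi/2$ on $[2/3,\infty)$. For $\tau\ge6q$, the *blend* from $x$ to $x'$ on the block $(s,s+\tau]$ is
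$$(1-\omega_t)x_t+\omega_tx'_t,\qquad\omega_t=\sin^2\varphi\big((t-s)/\tau\big).$$
It equals $x$ on the first $q$ rounds of the block and $x'$ on the last $q$. When blends are concatenated, a $q$-th difference that crosses a block boundary therefore involves only one of the sequences.

**Lemma 4** (Blending). *On every initial segment $I$ of the block, the blend $y$ satisfies*
$$V_I(y)\lesssim V_I(x)+V_I(x')+\tau^{-2q}\sum_{t\in I}\|x_t-x'_t\|^2 .$$

**Lemma 5** (Products). *For at most $n$ sequences $x_j$ of distributions, in the norm $\|\cdot\|_1$,*
$$V_{[1,T]}(\otimes_jx_j)\lesssim n^{2q-1}\sum_j\big(V_{[1,T]}(x_j)+1\big).$$

## 3 Learning Dynamics in Nonparametric Games

### 3.1 Learning dynamics

Each player runs the learner of the following theorem, which is proved in Sections 4 and 5. Its guarantee holds for arbitrary feedback.

**Theorem 6** (Regret and movement of one learner). *Let $p<1$, $D\ge1$ and $\bar T\in\mathbb N\cup\{\infty\}$. Suppose $\mathrm{sfat}_\alpha(A)$ is finite for all $\alpha>0$, and at most $D\alpha^{-p}$ when $D/\bar T\le\alpha\le1$. For every $c\ge1$ there is a deterministic learner such that, for all $T\le\bar T$ and all feedback,*
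$$\mathrm{Reg}_T\lesssim cD+\sqrt{DP_T},\qquad M_T\lesssim D+P_T/c^2 .$$
*If $p<1/2$, the same holds with $M_T$ replaced by $\sum_{t=2}^Td_H^2(x_t,x_{t-1})$.*

### 3.2 Regret bounds and analysis

**Theorem 7** (Regret upper bounds). *Consider games of complexity $(p,D)$.*

*(i) Let $p<1$. Put $\psi=\sqrt n$ if $p<1/2$, and $\psi=n^q$ otherwise. There are deterministic uncoupled dynamics, independent of $T$ and of the corruption, such that for all $i$ and $T$,*
$$\mathrm{Reg}_{i,T}\lesssim\psi D+\sqrt{D\min\{\hat S,T\}}+\hat C_i .$$

*(ii) Let $p\ge1$ and $\eta\in(0,1/2)$. For each $T$ there are such dynamics, depending on $T$, whose regret in the honest regime is $O_\eta\big(n^{1+1/(2\eta)}D\,T^{1-1/(p+\eta)}\big)$.*

*Proof.* (i) Use Theorem 6 with $\bar T=\infty$, in its Hellinger form if $p<1/2$. Let $W$ be the total movement of all suggested strategies, and let $P_i$ be player $i$'s variation. Put $\chi=\psi^2/n$.

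We have $\|\Delta^qu_{i,t}\|_{U_i}\le\|\Delta^q(\otimes_{j\ne i}x_{j,t})\|_1$. In round $t$, the played and suggested products differ by some $\epsilon_t\le2$ in $\ell_1$, and $\sum_t\epsilon_t\le\hat S$. Hence Lemma 5, or the subadditivity of $d_H^2$ when $p<1/2$, gives
$$P_i\lesssim\chi(W+n)+\hat S .$$
Summing the movement bounds over the players,
$$W\lesssim nD+\frac n{c^2}\big(\chi(W+n)+\hat S\big).$$
Take $c$ to be a sufficiently large constant times $\psi$. Then $W\lesssim nD+\hat S/\chi$, so $P_i\lesssim\psi^2D+\hat S$. Also $P_i\lesssim T$. Substitute these bounds in Theorem 6. Passing from suggested to played strategies adds at most $\hat C_i$.

(ii) Put $p'=1-\eta$ and $D'=DT^{1-1/(p+\eta)}$. For $\alpha\ge D'/T$ we have $D\alpha^{-p}\le D'\alpha^{-p'}$. Repeat the argument with $(p',D')$ and $\bar T=T$. ∎

Actions that realize different leaves of an $\alpha$-shattered tree are $2\alpha$ apart on some $f\in U$. So $\mathrm{sfat}_\alpha$ is at most the base-2 logarithm of a packing number. Theorem 7 thus gives the following bounds in the honest regime.

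- Binary games of Littlestone dimension $d\ge1$ have regret $O(\sqrt n\,d)$.
- Games with $m$ actions have regret $O(\sqrt n\log m)$, which recovers the best known bound.
- If actions lie in the unit ball of $\mathbb R^k$ and utilities are 1-Lipschitz in the player's own action, the regret is $O(\sqrt n\,k)$. No concavity is needed. Discretization would lose a factor $\log T$.
- If actions are functions in a Hölder ball of smoothness $s$ on $[0,1]^k$ and utilities are Lipschitz in the supremum norm, one can take $p=k/s$ (Kolmogorov and Tikhomirov, 1959). The regret is bounded when $s>k$.

## 4 The Bayesian Problem

This section contains the main estimate. We work under the assumptions of Theorem 6.

**Proposition 8.** *Let $\tau\ge6q$ be an integer, $c\ge1$ and $T\le\bar T$. Let $(u_1,\dots,u_T,a^*)$ be random with finitely many values, where $a^*\in A$. There are distributions $x_t$, each a function of $u_1,\dots,u_{t-1}$, such that*
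$$\mathbb E\Big[\sum_t\langle\delta_{a^*}-x_t,u_t\rangle+c\tau^{4q}M_T\Big]\lesssim c\tau^{2q+1}D+\mathbb EP_T/c .$$

We replace $A$ by the finite set of values of $a^*$, keeping the original norm $\|\cdot\|_U$, and fix $a_0\in A$. Let $r\ge2$ and $b\ge3$ be integers to be chosen later, and put $\alpha_k=b^{-2qk}$. For $h:U\to[0,1]$, define the convex set
$$\mathcal K(h,\rho)=\{\mu:\ \|f-h(f)\|_{L^r(\mu)}\le\rho\ \text{ for all }f\in U\}.$$
For $\mu,\mu'\in\mathcal K(h,\rho)$ we have $\langle\mu-\mu',f\rangle=\langle\mu-\mu',f-h(f)\rangle$. The Cauchy–Schwarz and Hölder inequalities therefore give
$$\|\mu-\mu'\|_*\le2\rho\,d_H(\mu,\mu'),\qquad\|\mu-\mu'\|_*\le2\rho\,\|\mu-\mu'\|_1^{1-1/r}.\tag{1}$$

### 4.1 Side information at each scale

**Lemma 9.** *For nonempty $B\subseteq A$, $f\in U$ and $\alpha>0$, there is $h_B(f)\in[0,1]$ such that both sets*
$$\{a\in B:f(a)>h_B(f)+\alpha\},\qquad\{a\in B:f(a)<h_B(f)-\alpha\}\tag{2}$$
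*have smaller $\mathrm{sfat}_\alpha$ than $B$.*

*Proof.* Let $\rho_+$ be the largest $\rho\in f(B)$ for which $B\cap\{f\ge\rho\}$ has the same dimension as $B$. Let $\rho_-$ be the smallest for which $B\cap\{f\le\rho\}$ does. Then $\rho_+-\rho_-<2\alpha$, since otherwise $B$ would shatter a deeper tree. Take $h_B(f)=(\rho_++\rho_-)/2$. ∎

We build filtrations $\mathcal G^0\subseteq\mathcal G^1\subseteq\cdots$, starting from $\mathcal G^0_t=\sigma(u_1,\dots,u_t)$. Level $k\ge1$ maintains a set $B\ni a^*$, initially $A$, and uses Lemma 9 at scale $\alpha_k$. In round $t$ it knows $\mathcal G^{k-1}_t$ and its own earlier answers, and proceeds as follows.

> While some set of the form (2) contains $a^*$ with conditional probability greater than $\alpha_k^r$, select one by a fixed rule and ask whether it contains $a^*$. If the answer is yes, replace $B$ by that set.

Each "no" shrinks the support of the posterior, and each "yes" lowers the dimension of $B$. So the loop ends, and the total number of "yes" answers over all rounds is at most $D_k=\mathrm{sfat}_{\alpha_k}(A)$.

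Let $\Lambda^k_t$ be the record of level-$k$ answers through round $t$. Put $\mathcal G^k_t=\mathcal G^{k-1}_t\vee\sigma(\Lambda^k_t)$, and let $h^k_t=h_B$ at the end of round $t$. At level 0, set $h^0_t=0$ and $D_0=0$.

A *reset* of level $k$ is a round with a "yes" at that level. We also count all times $t\le1$ and $t>T$ as resets of every level. Thus $h^k_t$ changes only at resets. When the loop ends,
$$\mathbb E\big[|f(a^*)-h^k_t(f)|^r\mid\mathcal G^k_t\big]\le3\alpha_k^r\le(2\alpha_k)^r\quad\text{for all }f\in U.\tag{3}$$
The same bound holds trivially at level 0.

**Lemma 10.** *Fix $k\ge0$, and put $H_{k+1}=D_{k+1}\log(e/\alpha_{k+1}^r)$.*

*(a) If $\zeta\in\mathcal K(h^{k+1}_t,6\alpha_{k+1})$ almost surely, then $\mathbb E[\zeta\mid\mathcal G^k_t]\in\mathcal K(h^k_t,3\alpha_k)$.*

*(b) There are numbers $0=J_1\le\dots\le J_T\le H_{k+1}$ such that, for $s\le t$ and every $\mathcal G^{k+1}_s$-measurable random distribution $\zeta$,*
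$$\mathbb E\,d_H^2\big(\mathbb E[\zeta\mid\mathcal G^k_t],\mathbb E[\zeta\mid\mathcal G^k_s]\big)\le J_t-J_s .$$

*Proof.* (a) Draw $a\sim\zeta$. Apply Minkowski's inequality, conditionally on $\mathcal G^k_t$, along the chain $f(a)$, $h^{k+1}_t(f)$, $f(a^*)$, $h^k_t(f)$. By (3), the $L^r$ norm of $f(a)-h^k_t(f)$ is at most $6\alpha_{k+1}+2\alpha_{k+1}+2\alpha_k\le3\alpha_k$.

(b) Write $\mathcal G=\mathcal G^k$ and $\Lambda=\Lambda^{k+1}$, and let $H$ denote Shannon entropy. Put $\iota_t=H(\Lambda_t\mid\mathcal G_t,\Lambda_{t-1})$. A question with yes-probability $\beta>\alpha_{k+1}^r$ has entropy at most $\beta\log(e/\beta)\le\beta\log(e/\alpha_{k+1}^r)$. The expected sum of these probabilities is the expected number of "yes" answers. The chain rule therefore gives $\sum_t\iota_t\le H_{k+1}$.

Define $J_t=\sum_{j\le t}\iota_j-H(\Lambda_t\mid\mathcal G_t)$. Conditioning reduces entropy, so $H(\Lambda_t\mid\mathcal G_t)\le H(\Lambda_s\mid\mathcal G_t)+\sum_{s<j\le t}\iota_j$. Consequently
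$$0\le H(\Lambda_s\mid\mathcal G_s)-H(\Lambda_s\mid\mathcal G_t)\le J_t-J_s .$$
The middle term is the expected KL divergence of the law of $\Lambda_s$ given $\mathcal G_t$ from its law given $\mathcal G_s$. On each atom of $\mathcal G_s$, $\zeta$ is a function of $\Lambda_s$. Data processing and $d_H^2\le\mathrm{KL}$ finish the proof. ∎

### 4.2 Removing one level of side information

A sequence $x$ is *admissible at level $k$* if it is adapted to $\mathcal G^k$ and $x_t\in\mathcal K(h^k_t,6\alpha_k)$ for all $t$. Define
$$\|\nu\|_{(k)}=\|\nu\|_1+\|\nu\|_*/\alpha_k,\qquad M^k(x)=\sum_{t:\ \text{no level-}k\text{ reset in }(t-q,t]}\|\Delta^qx_t\|_{(k)}^2 .$$
These norms increase with $k$. Jumps at resets are not counted in $M^k$. They are paid for at the next coarser level.

**Lemma 11.** *Let $\xi$ be admissible at level $k+1$, let $\tau\ge6q$ be an integer, and let $c>0$. Write $\alpha=\alpha_k$, $\theta=\alpha^2\tau^{-2q}$ and $N=1+D_k+D_{k+1}$. There is $x$, admissible at level $k$, with*
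$$\mathbb E\Big[\sum_t\langle\xi_t-x_t,u_t\rangle+cM^k(x)\Big]\le K_0\Big(c\,\mathbb EM^{k+1}(\xi)+c\tau^{1-2q}(N+H_{k+1})+\alpha\tau\theta^{-1/r}N+\frac{\alpha^2\tau^{4q}}c\mathbb EP_T\Big).$$
*Here $K_0\ge2$ depends only on $q$. If $k=0$, then $x_t$ is a function of $u_1,\dots,u_{t-1}$.*

*Proof.* All constants in this proof depend only on $q$. Write $\mathcal G=\mathcal G^k$, $h=h^k$ and $\|\cdot\|=\|\cdot\|_{(k)}$. Put $z_t=\mathbb E[\xi_t\mid\mathcal G_t]$, which lies in $\mathcal K(h_t,3\alpha)$ by Lemma 10(a). Since $u_t$ is $\mathcal G_t$-measurable, we may replace $\xi_t$ by $z_t$ on the left side. By (1),
$$\|\mu-\mu'\|\lesssim d_H(\mu,\mu')\lesssim1\quad\text{for }\mu,\mu'\in\mathcal K(h_t,6\alpha).\tag{4}$$

**Step 1: Construction.** An *anchor* is a multiple $s$ of $\tau$ with $-\tau\le s<T$. Its window is $W_s=[s-(q-1)\tau,\,s+2\tau]$. Let $E_s$ be the event that $W_s$ contains no reset of level $k$ or $k+1$. Put
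$$\beta_s=\Pr(E_s^c\mid\mathcal G_s),\qquad\Gamma_s=E_s\cap\{\beta_s\le1/2\}.$$
If $W_s\not\subseteq[2,T]$, then $\beta_s=1$ and $\Gamma_s$ is empty. Markov's inequality gives $\Pr(\Gamma_s^c)\le3\Pr(E_s^c)$.

Let $m_s$ be the expectation of the part of $M^{k+1}(\xi)$ formed by differences inside $W_s$. Define
$$e_s=\Pr(E_s^c)+J_{s+2\tau}-J_s+\tau^{2q-1}m_s$$
if $W_s\subseteq[2,T]$, and $e_s=1$ otherwise. Each time lies in $O(q)$ windows, so
$$\sum_s\Pr(E_s^c)\lesssim N,\qquad\sum_se_s\lesssim N+H_{k+1}+\tau^{2q-1}\mathbb EM^{k+1}(\xi).\tag{5}$$

On $\{\beta_s\le1/2\}$, define for $t\in(s,s+2\tau]$ the $\mathcal G_s$-measurable forecasts
$$\bar z_t=\frac{\mathbb E[z_t\mathbf 1_{E_s}\mid\mathcal G_s]}{1-\beta_s},\qquad\bar\xi_t=\frac{\mathbb E[\xi_t\mathbf 1_{E_s}\mid\mathcal G_s]}{1-\beta_s}.$$
Both lie in $\mathcal K(h_s,6\alpha)$. Indeed, $h_t=h_s$ on $E_s$, so for $\zeta\in\{z_t,\xi_t\}$,
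$$\mathbb E\big[\mathbf 1_{E_s}\langle\zeta,|f-h_s(f)|^r\rangle\mid\mathcal G_s\big]\le\mathbb E\big[\langle z_t,|f-h_t(f)|^r\rangle\mid\mathcal G_s\big]\le(3\alpha)^r .$$
Both forecasts are within $2\beta_s$ of $\mathbb E[z_t\mid\mathcal G_s]=\mathbb E[\xi_t\mid\mathcal G_s]$ in $\ell_1$. With (1) and (4), this gives
$$\|\bar z_t-\bar\xi_t\|\lesssim\min\{\beta_s/\alpha,\sqrt{\beta_s}\},\qquad\|\bar z_t-\bar\xi_t\|_*\lesssim\alpha\beta_s^{1-1/r}.\tag{6}$$

The forecast $\bar z$ is unbiased on $E_s$, while $\bar\xi$ is smooth. For $s\ge1$, the *plan* of anchor $s$ chooses between them:
$$y^s_t=\begin{cases}\bar z_t&\text{if }\beta_s\le\theta,\\ \bar\xi_t&\text{if }\theta<\beta_s\le1/2,\\ z_s&\text{if }\beta_s>1/2.\end{cases}$$

Let $\sigma(t)$ be the last level-$k$ reset at or before $t$. The *effective plan* $\tilde y^s_t$ equals $y^s_t$ if $s>\sigma(t)$. Otherwise it equals $z_{\sigma(t)}$ when $k\ge1$, and $\delta_{a_0}$ when $k=0$. On each block $(s,s+\tau]$, let $x$ be the blend from $\tilde y^{s-\tau}$ to $\tilde y^s$.

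Effective plans lie in $\mathcal K(h_t,6\alpha)$, so $x$ is admissible. For $k=0$, $x_t$ uses only information from anchors $s<t$.

**Step 2: Forecast error.** We claim that for $t\in(s,s+2\tau]$,
$$\mathbb E\big[\mathbf 1_{\Gamma_s}\|z_t-\bar z_t\|^2\big]\lesssim e_s .\tag{7}$$
By (6), the same bound then holds with $y^s_t$ in place of $\bar z_t$.

We may assume $W_s\subseteq[2,T]$. Take the nodes $t_l=s-(q-l)\tau$ for $l=1,\dots,q$, with Lagrange coefficients $\lambda_l$. For $t\ge s$, let $F_t\supseteq E_s$ be the event that $[t_1,t]$ contains no reset of level $k+1$. Let $\zeta_{l,t}$ equal $\xi_{t_l}$ on $F_t$ and $\xi_t$ otherwise. In both cases $\zeta_{l,t}\in\mathcal K(h^{k+1}_t,6\alpha_{k+1})$. Hence
$$v_{l,t}:=\mathbb E[\zeta_{l,t}\mid\mathcal G_t]\in\mathcal K(h_t,3\alpha).$$

Since $\sum_l\lambda_l(t)=1$,
$$z_t-\sum_l\lambda_l(t)v_{l,t}=\mathbb E\big[(\xi_t-\hat\xi_t)\mathbf 1_{F_t}\mid\mathcal G_t\big].$$
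By Jensen's inequality and Lemma 3 on $[t_1,t]$, the expected squared norm of the right side is $\lesssim\tau^{2q-1}m_s$.

Next, $\zeta_{l,t}=\zeta_{l,s}$ on $F_t$. Comparing through $\mathbb E[\zeta_{l,s}\mid\mathcal G_t]$ and using Lemma 10(b),
$$\mathbb E\,d_H^2(v_{l,t},v_{l,s})\le4\Pr(E_s^c)+2(J_t-J_s).$$
On $E_s$ we have $h_t=h_s$, so (4) applies to $v_{l,t}$ and $v_{l,s}$. The $\mathcal G_s$-measurable predictor $v=\sum_l\lambda_l(t)v_{l,s}$ therefore satisfies $\mathbb E[\mathbf 1_{\Gamma_s}\|z_t-v\|^2]\lesssim e_s$.

In any norm, $\mathbb E\|Z-\mathbb EZ\|^2\le4\mathbb E\|Z-v\|^2$ for a constant $v$. Applying this conditionally on $\mathcal G_s$ and $E_s$ proves (7).

**Step 3: Movement.** Let $V(\cdot)$ denote $V_{(s,s+2\tau]}(\cdot)$. Jensen's inequality gives $\mathbb E[\mathbf 1_{\{\beta_s\le1/2\}}V(\bar\xi)]\le2m_s$. If $\beta_s\le\theta$, then by (6),
$$V(\bar z)\lesssim V(\bar\xi)+\tau\beta_s^2/\alpha^2\le V(\bar\xi)+\tau^{1-2q}\beta_s .$$
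Thus $\mathbb EV(y^s)\lesssim\tau^{1-2q}e_s$.

Consider the block $(s,s+\tau]$. After a level-$k$ reset in $[s,s+\tau]$, the sequence $x$ is constant until the next reset or the end of the block. Those rounds contribute nothing to $M^k(x)$. Before such a reset, $x$ is a blend from $y^{s-\tau}$, or from a constant, to $y^s$. By (4), the two sequences are at distance $O(1)$. On $\Gamma_{s-\tau}\cap\Gamma_s$, their distance is at most $\|z_t-y^{s-\tau}_t\|+\|z_t-y^s_t\|$.

Lemma 4 and (7) now bound the expected contribution of the block by $O(\tau^{1-2q}(e_{s-\tau}+e_s))$. Therefore
$$\mathbb EM^k(x)\lesssim\tau^{1-2q}\sum_se_s .\tag{8}$$

**Step 4: Regret.** There are deterministic weights $w_{s,t}\in[0,1]$, supported on $t\in(s,s+2\tau]$, such that
$$\sum_t\langle z_t-x_t,u_t\rangle=\sum_{s,t}w_{s,t}\langle z_t-\tilde y^s_t,u_t\rangle .$$
Off $\Gamma_s$, each inner product is $O(\alpha)$ by (1). On $\Gamma_s$ we have $\tilde y^s=y^s$. Let $\hat u$ be the interpolant of $u$ at the nodes $t_l$, which is $\mathcal G_s$-measurable. Then
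$$\langle z_t-y^s_t,u_t\rangle=\langle z_t-\bar z_t,\hat u_t\rangle+\langle z_t-\bar z_t,u_t-\hat u_t\rangle+\langle\bar z_t-y^s_t,u_t\rangle .$$

The first term, multiplied by $\mathbf 1_{\Gamma_s}$, has mean zero. The second is at most
$$\alpha\|z_t-\bar z_t\|\,\|u_t-\hat u_t\|_U\le c\tau^{-2q}\|z_t-\bar z_t\|^2+\frac{\alpha^2\tau^{2q}}c\|u_t-\hat u_t\|_U^2 ,$$
and $\|u_t-\hat u_t\|_U^2\lesssim\tau^{2q-1}V_{W_s}(u)$ by Lemma 3. The third vanishes if $\beta_s\le\theta$. Otherwise it is $O(\alpha\theta^{-1/r}\beta_s)$ by (6).

Summing over $t$ and using (7), the expected contribution of anchor $s$ is
$$\lesssim c\tau^{1-2q}e_s+\frac{\alpha^2\tau^{4q}}c\,\mathbb E\big[\mathbf 1_{\Gamma_s}V_{W_s}(u)\big]+\alpha\tau\theta^{-1/r}\Pr(E_s^c).$$
Sum over the anchors, add $c$ times (8), and apply (5). ∎

### 4.3 Proof of Proposition 8

Choose $r\ge\max\{2q,12q/\gamma\}$, and then $b\ge3$ with $b^\gamma\ge2K_0$. If $\alpha_1<D/T$, then $T\lesssim D$ and the constant strategy $\delta_{a_0}$ suffices. Otherwise, let $L\ge1$ be the largest index with $\alpha_L\ge D/T$. Then $\alpha_LT\lesssim D$, and $D_k\le Db^{2qpk}$ for $k\le L$.

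Put $\tau_k=b^k\tau$ and $c_k=K_0^kc\tau^{4q}$. Let $x^L_t$ be the law of $a^*$ given $\mathcal G^L$ at the last level-$L$ reset at or before $t$. It is admissible by (3). For $k=L-1,\dots,0$, obtain $x^k$ from $x^{k+1}$ by Lemma 11 with parameters $(\tau_k,c_k)$. Define
$$\Phi_k=\mathbb E\Big[\sum_t\langle\delta_{a^*}-x^k_t,u_t\rangle+c_kM^k(x^k)\Big].$$

We have $M^L(x^L)=0$. Both $x^L_t$ and the law of $a^*$ given $\mathcal G^L_t$ lie in $\mathcal K(h^L_t,2\alpha_L)$. So (1) gives $\Phi_L\lesssim\alpha_LT\lesssim D$.

Since $K_0c_k=c_{k+1}$, the first term of Lemma 11 is absorbed into $\Phi_{k+1}$. Substituting the parameters in the other three terms,
$$\Phi_k-\Phi_{k+1}\lesssim c\tau^{2q+1}D\,(k+1)(K_0b^{-\gamma})^k+\tau^{1+2q/r}D\,b^{(6q/r-\gamma)k}+K_0^{-k}\,\mathbb EP_T/c .$$
All three series converge, and $\tau^{1+2q/r}\le\tau^{2q+1}$. Finally, $M^0(x^0)\ge M_T$, and $x^0_t$ depends only on past feedback. ∎

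## 5 From the Bayesian Problem to a Learner

We now prove Theorem 6. Appendix D gives the changes needed for its Hellinger form.

**Step 1: Minimax duality.** Map each $a\in A$ to $(f(a))_{f\in U}$, and let $\bar A$ be the closure of the image in the compact space $[0,1]^U$. For now, allow the learner to play Radon probability measures on $\bar A$. A learner assigns such a measure to each history. With the product of the weak* topologies, learners form a compact convex set.

For a feedback sequence of length $T\le\bar T$ and an action $a$, consider the payoff
$$\sum_t\langle\delta_a-x_t,u_t\rangle+c\tau^{4q}M_T-K_1P_T/c .$$
It is convex and lower semicontinuous in the learner. We use the following minimax theorem (Fan, 1953). If a function is convex and lower semicontinuous in a variable ranging over a compact convex set, and affine in a variable ranging over a convex set, then its min–sup equals its sup–min.

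Let the second variable be a finitely supported prior on pairs of a sequence and an action. Pad its sequences with zeros to a common length. This preserves regret, does not decrease movement, and adds $O(1)$ to the variation. Proposition 8 then bounds the sup–min. So, for a suitable $K_1\ge1$, there is a learner $\mathcal L(\tau,c)$ with
$$\mathrm{Reg}_T+c\tau^{4q}M_T\le K_1\big(c\tau^{2q+1}D+P_T/c\big)\tag{9}$$
for all feedback and all $T\le\bar T$.

**Step 2: Slowing down when the regret is negative.** Inequality (9) bounds the movement as long as the regret is not too negative. Put $\tau_j=6q\cdot2^j$ and $B_j=K_1c\tau_j^{2q+1}D\ge\tau_j$.

Phase $j\ge0$ starts a fresh copy of $\mathcal L(\tau_j,c)$. It ends when that copy's own regret first falls to $-2B_{j+1}$ or below. Regret changes by at most 1 per round, so the phase lasts at least $\tau_j$ rounds. During the first $\tau_j$ rounds of phase $j\ge1$, keep copy $j-1$ running and play the blend from it to copy $j$. At all other times, play the current copy.

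Blending adds at most $\tau_j$ to the regret of phase $j$. If round $T$ is in phase $J$, then
$$\mathrm{Reg}_T\le-\sum_{j=1}^J2B_j+\sum_{j=0}^J\tau_j+B_J+K_1P_T/c\lesssim cD+P_T/c .\tag{10}$$

While copy $j$ runs, its regret is at least $-2B_{j+1}-1-\tau_{j+1}\ge-4B_{j+1}$. By (9), its movement is $\lesssim\tau_j^{1-2q}D+P^{(j)}/c^2$, where $P^{(j)}$ is the variation during its lifetime. At most two copies run at once, and $\sum_j\tau_j^{1-2q}\lesssim1$. Lemma 4 therefore gives
$$M_T\lesssim D+P_T/c^2 .\tag{11}$$

**Step 3: Adapting to the variation.** Run the learner of Step 2 with parameter $2^ec$, starting from $e=0$. Whenever $P_t>4^ec^2D$, restart it with the smallest $e$ for which $P_t\le4^ec^2D$.

One round adds $O(1)$ to the variation. By (10) and (11), the run with index $e$ has regret $\lesssim2^ecD$ and movement $\lesssim D$, including the jump at its start. If the last index is $e\ge1$, then $P_T>4^{e-1}c^2D\ge ec^2D$. Summing over the runs gives both bounds of Theorem 6.

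**Step 4: Finite support.** Appendix C converts the measures online into finitely supported distributions on $A$. The conversion adds $O(1)$ to the regret, and the new movement is $\lesssim M_T+1$. ∎

## 6 Lower Bounds for Nonparametric Games

The following bound holds in the honest regime, in the model of Section 2.2, where players know their classes but not the game. It remains true if the players pool their observations.

**Theorem 12** (Lower bounds). *Let $p\ge0$ and let $D\ge1$ be an integer. Put $\varepsilon_l=\min\{1,(D/l)^{1/p}\}$, or $\varepsilon_l=\mathbf 1\{l\le D\}$ if $p=0$. There is a class $U$ such that, for any deterministic dynamics, some two-player game of complexity $(p,D)$ with $U_1=U_2=U$ satisfies*
$$\mathrm{Reg}_{1,T}+\mathrm{Reg}_{2,T}\ge\sum_{t=1}^T\varepsilon_t\quad\text{for all }T .$$
*For $T\ge D$, the right side is at least $D$. It is at least $D\log(T/D)$ if $p=1$, and at least $D^{1/p}T^{1-1/p}$ if $p>1$. For $p=0$ the game is binary.*

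*Proof.* Let $A=\mathbb N^{\mathbb N}$. Let $U$ consist of the zero function and the functions $\varepsilon_l\mathbf 1\{a\text{ begins with }v\}$ for $l\ge1$ and $v\in\mathbb N^l$.

In an $\alpha$-shattered tree, every node has $\varepsilon_l\ge2\alpha$. Along the path that always turns right, each string $v$ properly extends the previous one, because both turns must be realizable. The depth is therefore at most the number of $l$ with $\varepsilon_l\ge2\alpha$, which is at most $D\alpha^{-p}$.

For a hidden $w\in A$, let $\ell(a)$ be the length of the longest common prefix of $a$ and $w$. Define
$$u_1(a,a')=\varepsilon_{\ell(a')+1}\mathbf 1\{\ell(a)>\ell(a')\},\qquad u_2(a,a')=u_1(a',a),$$
with $u_1(\cdot,w)=0$. Each player's utility functions belong to $U$.

We choose $w$ inductively. Suppose the strategies of round $t$ are determined by $w_1,\dots,w_{t-1}$. Choose $w_t$ to differ from the $t$-th symbol of every action in their finite supports. These actions then have $\ell\le t-1$. So the feedback in round $t$ is determined by $w_1,\dots,w_t$, and the induction continues.

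Compare both players with the action $w$. At a supported profile $(a,a')$ of round $t$, their instantaneous regrets sum to
$$\varepsilon_{\ell(a')+1}\mathbf 1\{\ell(a)\le\ell(a')\}+\varepsilon_{\ell(a)+1}\mathbf 1\{\ell(a')\le\ell(a)\}\ge\varepsilon_t .$$
Take expectations and sum over $t$. ∎

## A Additional Related Work

**Fast rates in finite games.** Regret bounds with a negative movement term are due to Syrgkanis et al. (2015). Anagnostides et al. (2022) combined them with nonnegative regret to bound movement. Step 2 of Section 5 applies the cautiousness principle of Soleymani et al. (2025). Higher-order differences were introduced to this area by Daskalakis et al. (2021), and higher-order prediction is used by Liu et al. (2026) and Abbadi et al. (2026). The use of Hellinger distance to obtain $\sqrt n$ follows Soleymani and Piliouras (2026).

**Nonparametric online learning.** Rakhlin et al. (2015) developed the minimax approach to sequential dimensions, and Alon et al. (2021) obtained the optimal adversarial rate for Littlestone classes by chaining. Proper learners were studied by Hanneke et al. (2021), Daskalakis and Golowich (2022), and Chase and Mehalel (2026). Daskalakis and Golowich observed that existing minimax arguments do not yield the stability needed in games. We address this by including movement in the payoff. Our exponent $1-1/p$ is the one they found for realizable regression.

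**Tools.** Lemma 9 is a scale-sensitive form of Littlestone's (1988) standard optimal algorithm. The splitting in Section 4.1 resembles the stable regularity lemma of Malliaris and Shelah (2014). Bounding Bayesian regret by entropy follows Russo and Van Roy (2016), and its use in adversarial problems follows Bubeck et al. (2015). Lemma 5 uses a discrete form of pointwise interpolation inequalities (Maz'ya and Shaposhnikova, 1999). Lemma 13 adapts classical facts about measures on stable formulas (Keisler, 1987). The game in Theorem 12 is a hidden-prefix variant of "guess the larger number."

## B Deferred Proofs from Section 2

**Proof of Lemma 3.** Each $\lambda_l$ is a product of $q-1$ affine functions. On $I$, each factor is bounded by $4q$ and has slope at most $4q/N$ in absolute value. This gives the first bound.

Subtracting a polynomial of degree less than $q$ from $g$ changes neither $S$ nor $g-\hat g$. So assume $g$ vanishes at the first $q$ points of $I$. Summing $\Delta^qg$ a total of $q-i$ times gives $\|\Delta^ig_t\|\le N^{q-i-1}S$. The case $i=0$ and the first bound give $\|\Delta^i\hat g_t\|\lesssim N^{q-i-1}S$. ∎

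**Proof of Lemma 4.** If $|I|\le\tau/3$, then $y=x$ on $I$. Otherwise, put $g=x'-x$ and cut $I$ into $2q$ consecutive pieces, each with at least $|I|/(4q)$ points. In every second piece, choose a node that minimizes $\|g_t\|$. For $i<q$, Lemma 3 gives
$$\|\Delta^ig_t\|^2\lesssim\tau^{-2i-1}\sum_{t'\in I}\|g_{t'}\|^2+\tau^{2(q-i)-1}V_I(g).$$
Apply the discrete Leibniz rule to $y=x+\omega g$, using $|\Delta^{q-i}\omega|\lesssim\tau^{i-q}$, and sum over $t$. ∎

**Proof of Lemma 5.** Extend each $x_j$ to $\mathbb Z$ by its first and last values. This adds $O(1)$ to its movement. Define
$$Z_{j,t}=\sup_{N\ge1}\frac1N\sum_{t-N<t'\le t}\|\Delta^qx_{j,t'}\|_1\le2^q .$$
For $0<i<q$ and $N\ge2q$, Lemma 3 on $(t-N,t]$ gives $\|\Delta^ix_{j,t}\|_1\lesssim N^{-i}+N^{q-i}Z_{j,t}$. Take $N=\lceil4qZ_{j,t}^{-1/q}\rceil$, or let $N\to\infty$ if $Z_{j,t}=0$. This yields $\|\Delta^ix_{j,t}\|_1\lesssim Z_{j,t}^{i/q}$, which also holds for $i=q$.

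Put $\bar Z_{j,t}=\max_{t-q\le t'\le t}Z_{j,t'}$. The Leibniz rule expands $\Delta^q(\otimes_jx_j)_t$ over all ways of assigning the $q$ differences to the factors. The $\ell_1$ norm is multiplicative over tensor products, so
$$\|\Delta^q(\otimes_jx_j)_t\|_1^2\lesssim\Big(\sum_j\bar Z_{j,t}^{1/q}\Big)^{2q}\le n^{2q-1}\sum_j\bar Z_{j,t}^2 .$$
The Hardy–Littlewood maximal inequality on $\ell_2(\mathbb Z)$ gives $\sum_tZ_{j,t}^2\lesssim\sum_t\|\Delta^qx_{j,t}\|_1^2$. Summing over $t$ completes the proof. ∎

## C Deferred Details from Section 5

Diameters in $\bar A$ refer to the metric $\sup_f|f(a)-f(a')|$, and closed sets to the product topology. A tree that is $\alpha$-shattered by $\bar A$ is $(\alpha/2)$-shattered by $A$. So $\bar A$ has finite dimension at every scale.

**Lemma 13.** *Let $\alpha,\epsilon>0$.*

*(a) For every Radon probability measure $\mu$ on $\bar A$, finitely many closed sets of diameter at most $2\alpha$ cover all but $\epsilon$ of its mass.*

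*(b) For every $\bar a\in\bar A$, there is a finitely supported distribution $v$ on $A$ with $\|v-\delta_{\bar a}\|_*\le6\alpha$.*

*Proof.* (a) Let $F$ be closed with positive measure. Among its closed subsets of positive measure, choose $G$ with the least $\mathrm{sfat}_\alpha$, and replace $G$ by the support of $\mu|_G$. Suppose two points of $G$ differ by more than $2\alpha$ on some $f$, and let $\rho$ be the midpoint of the two values. Then $G\cap\{f\ge\rho+\alpha\}$ and $G\cap\{f\le\rho-\alpha\}$ both have positive measure. By minimality they have the same dimension as $G$, so $G$ shatters a deeper tree. This is impossible, and hence $G$ has diameter at most $2\alpha$.

Now take a countable union of closed sets of diameter at most $2\alpha$ whose measure is as large as possible. If its complement had positive measure, inner regularity would supply another set $F$ inside it, a contradiction. So a finite subunion covers all but $\epsilon$.

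(b) Starting from $U_0=\emptyset$, choose actions $a_l\in A$ and finite sets $U_l\subseteq U$ inductively. Let $a_l$ be within $\alpha$ of $\bar a$ on every function in $U_{l-1}$. Let $U_l\supseteq U_{l-1}$ contain, for every $f\in U$, a function within $\alpha$ of $f$ at $\bar a,a_1,\dots,a_l$.

Fix $f$, and suppose $f(a_l)\ge f(\bar a)+5\alpha$ for the indices $l_1<\dots<l_m$. Let $g_i\in U_{l_i}$ approximate $f$ as above. Then
$$g_i(a_{l_j})\ge f(\bar a)+4\alpha\ \ (j\le i),\qquad g_i(a_{l_j})\le f(\bar a)+2\alpha\ \ (j>i).$$
Binary search with the threshold $f(\bar a)+3\alpha$ gives an $\alpha$-shattered tree of depth $\lfloor\log_2m\rfloor$. Hence $m<2^{\mathrm{sfat}_\alpha(A)+1}$. The same bound holds for downward deviations. The uniform distribution on sufficiently many of the $a_l$ therefore works for all $f$ at once. ∎

**The conversion.** Let $\mu_t$ be the measures produced by Step 3 of Section 5. For each $j\ge0$, maintain a growing list of closed sets of diameter at most $4^{-j}$. Attach to each set a finitely supported distribution on $A$ that is within $2\cdot4^{-j}$ of all its points in $\|\cdot\|_*$. In round $t$, extend the list to cover all but $2^{-t}$ of $\mu_t$. Lemma 13 makes both operations possible.

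Obtain $v^j_t$ from $\mu_t$ by replacing each point with the distribution attached to the first listed set that contains it. Send uncovered points to a fixed action. Then $v^j_t$ is finitely supported, and
$$\|v^j_t-\mu_t\|_*\le2\cdot4^{-j}+2^{-t}.$$
For $t\le T$, $v^j_t$ is also within $2^{1-t}$ in $\ell_1$ of the image of $\mu_t$ under one fixed kernel, namely the one defined by the list at round $T$. Kernels contract $\ell_1$, so $V_I(v^j)\lesssim V_I(\mu)+\sum_{t\in I}2^{-t}$ for every $I\subseteq[1,T]$.

With $\tau_j=6q\cdot2^j$, play $v^0$ up to round $\tau_0$. On $(\tau_j,2\tau_j]$, play the blend from $v^j$ to $v^{j+1}$. The added regret is $\lesssim\sum_j\tau_j4^{-j}+\sum_t2^{-t}\lesssim1$. By Lemma 4, the movement is $\lesssim V_{[1,T]}(\mu)+1$.

## D The Hellinger Form of Theorem 6

Let $p<1/2$, so that $q=1$. In $M_T$, $M^k$ and $V_I$, replace each squared norm of a difference of distributions by $d_H^2$.

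**Blending and Section 5.** For $a,a'\ge0$, the function $\phi\mapsto\sqrt{a\cos^2\phi+a'\sin^2\phi}$ is $|\sqrt a-\sqrt{a'}|$-Lipschitz. Together with joint convexity, this proves Lemma 4 for $d_H^2$.

The function $d_H^2$ is weak* lower semicontinuous, because
$$2-d_H^2(\mu,\nu)=\inf_g\Big(\int g\,d\mu+\int g^{-1}\,d\nu\Big),$$
where $g$ ranges over positive continuous functions. It also contracts under kernels and is at most the $\ell_1$ distance. So Section 5 and Appendix C apply unchanged. Section 4.3 applies once Lemma 11 is proved for $d_H^2$.

**Lemma 11 for $d_H^2$.** Keep the construction of Step 1, but use the constant plans
$$y^s\in\arg\max_{\mu\in\mathcal K(h_s,3\alpha)}\big\{\langle\mu,u_s\rangle-\kappa\,d_H^2(\mu,z_s)\big\},\qquad\kappa=K_2c\tau^{-2},$$
where $K_2$ is a large absolute constant. Put $X_s=d_H^2(y^s,z_s)$ and $Y_{s,t}=d_H^2(z_t,z_s)$.

On $E_s$, the point $z_t$ is feasible in this maximization for every $t\in(s,s+2\tau]$. By optimality and (1),
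$$\begin{aligned}\langle z_t-y^s,u_t\rangle&\le\kappa Y_{s,t}-\kappa X_s+6\alpha\|u_t-u_s\|_U\big(\sqrt{Y_{s,t}}+\sqrt{X_s}\big)\\&\le\tfrac32\kappa Y_{s,t}-\tfrac12\kappa X_s+36\alpha^2\|u_t-u_s\|_U^2/\kappa .\end{aligned}$$
The weights $w_{s,t}$ sum to $\tau$ over $t$. So on $E_s$, anchor $s$ contributes the negative term $-K_2cX_s/(2\tau)$. Off $E_s$, it contributes $O(\alpha\tau)$ to the regret.

The movement in the block $(s,s+\tau]$ is $\lesssim(X_{s-\tau}+Y_{s-\tau,s}+X_s)/\tau$ on $E_{s-\tau}\cap E_s$, and $\lesssim1/\tau$ otherwise. For large $K_2$, the negative terms cancel all the $X$-terms in $cM^k(x)$.

Finally, when $W_s\subseteq[2,T]$, joint convexity and Lemma 10(b) give
$$\mathbb EY_{s,t}\le2\,\mathbb E\,d_H^2(\xi_t,\xi_s)+2(J_t-J_s)\lesssim e_s ,$$
and $\|u_t-u_s\|_U^2\lesssim\tau V_{W_s}(u)$. Summing over $s$ and $t$ and applying (5) yields the inequality of Lemma 11. ∎
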